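\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}{Definition}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Err}{Err}

\title{Universality for Bounded Degree Spanning Trees in Random and Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a graph on $n$ vertices $\Delta$-universal if it contains every $n$-vertex tree of maximum degree at most $\Delta$. We prove the following for every fixed $\Delta$.
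\begin{enumerate}
\item The sharp threshold for $\bG(n,p)$ to be $\Delta$-universal is $\frac{\log n}{n}$, and in fact $p=\frac{\log n+O_\Delta(\log\log n)}{n}$ suffices. Montgomery's theorem gave this threshold up to a constant factor. Likewise, when $n/k$ is a fixed integer, the bipartite graph $\bG(k,n,p)$ contains all bounded degree spanning forests with the right color classes at $\frac{\log n}{k}$, which is the threshold found by Balachandran and Kush for the Normalized Matching Property.
\item There is a constant $d_0=O(\Delta^6)$ such that, for every fixed $d\ge d_0$, a random $d$-regular graph is $\Delta$-universal with high probability.
\end{enumerate}
Both results come from a theorem on unions of a bounded number of random permutations, which also applies to sparse graphs other than trees. We plant a copy of the tree, expand the likelihood ratio into Fourier levels of the symmetric group, and bound each level for all trees at once.
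\end{abstract}

\section{Introduction}
Fix an integer $\Delta\ge2$. A graph on $n$ vertices is \emph{$\Delta$-universal} if it contains a copy of every $n$-vertex tree of maximum degree at most $\Delta$. This paper is about two problems.
\begin{enumerate}
\item Isolated vertices keep the random graph $\bG(n,p)$ from having any spanning tree until $p$ reaches $\frac{\log n}{n}$. Is $\bG(n,p)$ already $\Delta$-universal at $p=\frac{(1+\ep)\log n}{n}$?
\item A regular graph has no isolated vertices to begin with. Does the logarithm then disappear altogether? That is, is the random $d$-regular graph $\bG_{n,d}$ $\Delta$-universal for some constant $d$?
\end{enumerate}
Here and below we ask that a property hold \emph{with high probability} ({\it whp}), that is, with probability tending to $1$ as $n\to\infty$.

Our starting point is the work of Balachandran and Kush \cite{BK} on the Normalized Matching Property (NMP). A bipartite graph $G(X,Y)$ has NMP if $|N(S)|/|Y|\ge|S|/|X|$ for all $S\subseteq X$. This is a statement about spanning forests. It holds exactly when the edges carry nonnegative weights with a constant positive sum at the vertices of each side, and an extreme such weighting is supported on a forest. If $|Y|=r|X|$, the forest can be taken to consist of $|X|$ stars with $r$ leaves each. Balachandran and Kush showed that the random bipartite graph $\bG(k,n,p)$, with $k\le n\le\exp(o(k))$, acquires such a forest at the sharp threshold $\frac{\log n}{k}$ at which it loses its isolated vertices. They also showed that pseudorandom bipartite graphs are almost spanned by copies of certain small trees, which they call Euclidean trees. Both of their proofs depend on the special shape of the forest. The two problems above ask what happens when the shape is arbitrary, so that no condition of Hall's type is available.

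The first problem has a long history. Kahn conjectured that any given bounded degree tree appears in $\bG(n,p)$ at $p=O(\frac{\log n}{n})$; see \cite{KLW}. Alon, Krivelevich and Sudakov \cite{AKS} embedded all such trees with $(1-\ep)n$ vertices at $p=O(1/n)$, and Krivelevich \cite{Kri} embedded a given spanning one at $p=n^{-1+o(1)}$. Montgomery \cite{Mon} proved Kahn's conjecture, and showed that $\bG(n,p)$ is even $\Delta$-universal at $p=C_\Delta\frac{\log n}{n}$. For a single tree, this order of magnitude also follows from the theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}. The constant $1+\ep$ was obtained for special classes of trees. Hefetz, Krivelevich and Szab\'o \cite{HKS} treated trees with linearly many leaves or with a bare path of linear length, and Montgomery \cite{Mon0} treated combs and trees with many long bare paths. To our knowledge the problem has remained open in general, even for one tree at a time. Our first result settles it.

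\begin{theorem}\label{thm:gnp}
For every $\Delta$ there is a constant $C=C(\Delta)$, and for every $\Delta$ and $r\ge1$ there is a constant $C'=C'(\Delta,r)$, such that the following hold.
\begin{enumerate}
\item If $p\ge\frac{\log n+C\log\log n}{n}$, then {\it whp} $\bG(n,p)$ is $\Delta$-universal.
\item If $n=rk$ and $p\ge\frac{\log n+C'\log\log n}{k}$, then {\it whp} $\bG(k,n,p)$ contains every forest of maximum degree at most $\Delta$ with color classes of sizes $k$ and $n$.
\end{enumerate}
\end{theorem}

If the numerators are replaced by $\log n-\omega$ with $\omega\to\infty$, then both graphs have isolated vertices {\it whp}. So both thresholds are sharp. Applied to a forest of stars, the second item recovers the threshold of \cite{BK} when $n/k$ is a fixed integer.

The second problem is the random case of a question of Alon, Krivelevich and Sudakov \cite{AKS}. They asked whether a $d$-regular graph whose nontrivial eigenvalues are at most $\lambda$ in absolute value must be $\Delta$-universal once $d/\lambda$ exceeds a suitable constant. Hyde, Morrison, M\"uyesser and Pavez-Sign\'e \cite{HMMP} proved this when $d/\lambda\ge C\log^3n$, a condition which forces $d$ to grow with $n$. For constant $d$, the Hamilton path is covered by Robinson and Wormald \cite{RW} in random regular graphs, and by \cite{DMMPS} in expanders. Factors of small trees in $\bG_{n,d}$ were found by Diskin, Hoshen and Zhukovskii \cite{DHZ}. Our second result covers all bounded degree trees simultaneously.

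\begin{theorem}\label{thm:reg}
For every $\Delta$ there is $d_0=O(\Delta^6)$ such that, for every fixed $d\ge d_0$, {\it whp} $\bG_{n,d}$ is $\Delta$-universal. (As usual, $dn$ is even.)
\end{theorem}

We derive both theorems from one statement about random permutations. Let $R$ be a fixed graph on $[b]=\{1,\dots,b\}$, with loops allowed and with at least one edge. Let $V=V_1\sqcup\dots\sqcup V_b$, where each \emph{part} $V_i$ has size $n$. An \emph{$R$-graph} is a simple graph on $V$ in which every edge joins $V_i$ to $V_{i'}$ for some edge $ii'$ of $R$. To form the random multigraph $\bS_R(n,q)$, choose $q$ independent uniform bijections $V_i\to V_{i'}$ for each edge $ii'$ of $R$, and join every vertex to its images. When $R$ is a single loop, this is the union of $q$ random permutations of $[n]$.

For a graph $F$, write $|F|$, $v(F)$ and $c(F)$ for its numbers of edges, vertices and components.

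\begin{definition}
Let $A\ge2$ be an integer. An $R$-graph is \emph{$A$-sparse} if each of its subgraphs $F$ satisfies
\[
n^{|F|-v(F)+c(F)}\le A^{|F|}.
\]
A family of graphs is \emph{$A$-small} if, for every $t$, the subgraphs of its members that have $t$ edges and no isolated vertices fall into at most $A^t$ isomorphism classes.
\end{definition}

\begin{theorem}\label{thm:main}
Fix $R$, $\Delta$ and $A$. There is $q=O_{R,A}(\Delta^6)$ with the following property. Let $\cH=\cH(n)$ be a family of $A$-sparse $R$-graphs of maximum degree at most $\Delta$, which is either $A$-small or consists of a single graph. Then {\it whp} $\bS_R(n,q)$ contains a copy of every member of $\cH$.
\end{theorem}

Forests are $A$-sparse for every $A$. They also form a $16$-small family. Indeed, joining a new root to one vertex of each component turns a forest with $t$ edges and no isolated vertices into a rooted tree with at most $2t$ edges, and there are at most $4^{2t}$ of those. Another example, for a suitable $A=A(\gamma)$, is the family of all $2$-regular graphs whose cycles have length at least $\gamma\log n$. The conclusions of Theorems \ref{thm:gnp} and \ref{thm:reg} hold for all these families, with constants that also depend on $A$.

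The proof does not build an embedding step by step. We plant a random copy of $H$ in the permutations, and study the likelihood ratio $L_H$ of the planted model against the uniform one. Wherever $L_H>0$, there is a copy of $H$. Two observations control $L_H$. First, regularity cancels every term of its Fourier expansion that has a vertex of degree one, and what remains decays geometrically with the level. Second, at level $s$ the functions $L_H$ span a space whose dimension is only exponential in $s$, however many graphs $H$ there are. The second observation is what gives universality.

Several of the tools are borrowed. Expanding a likelihood ratio by degree is standard in the study of planted problems \cite{KWB}, and Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ} used planting and second moments to prove the spread lemma of \cite{FKNP}. Han and Niles-Weed \cite{HN} use a doubly centered expansion to bound second moments of permutation mixtures. The level decomposition of functions on the symmetric group is as in \cite{EFP}. Our last step is a version, uniform in $H$, of the small subgraph conditioning method of Robinson and Wormald \cite{RW} and Janson \cite{Jan}. Glock, Lichev and Sgueglia \cite{GLS} recently coupled the random graph with almost independent perfect matchings; we use a simpler coupling of this kind.

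Section \ref{sec:prelim} collects the Fourier analytic lemmas. We prove Theorem \ref{thm:main} in Section \ref{sec:perm}, and deduce Theorems \ref{thm:gnp} and \ref{thm:reg} in Section \ref{sec:threshold}. Section \ref{sec:conc} lists some open questions, and the Appendix contains a computation of short cycle counts.

\section{Preliminaries}\label{sec:prelim}
Throughout, $n$ is large. We write $(n)_r=n(n-1)\cdots(n-r+1)$, and use the bound $(n)_r\ge(n/e)^r$ for $0\le r\le n$.

Let $J$ be a finite set of \emph{colors}. Each color $j$ has a source $X_j$ and a target $Y_j$, which are parts of $V$ and may coincide. Let $\Omega$ be the set of tuples $\pi=(\pi_j)_{j\in J}$ of bijections $\pi_j:X_j\to Y_j$, with the uniform measure. Norms of functions on $\Omega$ are $L^2$ norms for this measure. We view $\pi$ as a digraph on $V$, with an arc $(x,\pi_j(x))$ of color $j$ for every $x\in X_j$. A \emph{relabelling} is a permutation of $V$ that preserves each part. After numbering the vertices of each part, $\Omega$ becomes the group $S_n^J$, and relabellings act on it by left and right translations.

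The irreducible representations $W_\lambda$ of $S_n$ are real, and are indexed by the partitions $\lambda$ of $n$. The \emph{level} of $\lambda$ is $n-\lambda_1$. Let $M_s$ be the permutation representation on ordered $s$-tuples of distinct elements of $[n]$.

\begin{fact}\label{fact:young}
$M_s$ contains no $W_\lambda$ of level greater than $s$. If $\lambda$ has level exactly $s$, then $W_\lambda$ occurs in $M_s$ with some multiplicity $\nu_\lambda\ge1$, and $\dim W_\lambda\le\binom ns\nu_\lambda$.
\end{fact}

This follows from Young's rule \cite{Sag}, which identifies $\nu_\lambda$ with the number of standard tableaux on $\lambda$ with its first row removed. A standard tableau of shape $\lambda$ is determined by one of these together with the set of $s$ entries below the first row.

For a function $L$ on $\Omega$ and a vector $\bs=(s_j)_{j\in J}$, let $L^{\bs}$ be the component of $L$ on the representations $\bigotimes_jW_{\lambda^j}$ in which each $\lambda^j$ has level $s_j$. Let $L^{=s}$ be the sum of the $L^\bs$ with $\sum_js_j=s$, and let $L^{\le s}=\sum_{t\le s}L^{=t}$. These components are orthogonal, and taking them commutes with relabelling. By Fact \ref{fact:young}, $L^{\le s}$ is a linear combination of indicators of events that prescribe at most $s$ colored arcs.

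Fix $\bs$, with total $s\ge1$, and take a set $S$ of $s$ \emph{slots}, of which $s_j$ have color $j$. Write $j(a)$ for the color of the slot $a$. A \emph{tuple} is a list $z=(x_a,y_a)_{a\in S}$ with $x_a\in X_{j(a)}$ and $y_a\in Y_{j(a)}$, so it has $2s$ coordinates. It is \emph{proper} if slots of the same color have distinct $x_a$ and distinct $y_a$. A \emph{tensor} is a real function on tuples, and tensors carry the usual inner product $\langle B,G\rangle=\sum_zB(z)G(z)$. A tensor is \emph{balanced} if its sum over any one coordinate, with the others fixed, is zero.

If $L$ is a probability density on $\Omega$, let $\Theta_L(z)$ be the probability under $L$ that $\pi_{j(a)}(x_a)=y_a$ for all $a\in S$, for proper $z$. Put $\Theta_L(z)=0$ for all other $z$.

\begin{lemma}\label{lem:plancherel}
There is a space of balanced tensors supported on proper tuples, with orthogonal projection $\Pi$, such that the following holds. For every density $L$, the function $L^\bs$ is the image of $\Pi\Theta_L$ under a linear map that does not depend on $L$, and
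\[
\|L^\bs\|^2\le\prod_{j}\binom n{s_j}\cdot\|\Pi\Theta_L\|^2 .
\]
\end{lemma}
\begin{proof}
Let $N_t\subseteq M_t$ be the sum of the subrepresentations of level $t$, and put $N=\bigotimes_jN_{s_j}$. The functions in $M_t$ that ignore a given coordinate form a copy of $M_{t-1}$, so they are orthogonal to $N_t$. Thus a function in $N_t$, extended by zero to all of $[n]^t$, sums to zero in each coordinate. The space in the statement is $N\otimes N$.

The tensor $\Theta_L$ is the matrix of the average, under $L$, of the action of $\pi$ on $\bigotimes_jM_{s_j}$. This operator preserves $N$, and $\Pi\Theta_L$ is the matrix of its restriction to $N$. That restriction is a direct sum of the Fourier coefficients $\widehat L(\boldsymbol\lambda)$ of level $\bs$, each repeated $\prod_j\nu_{\lambda^j}$ times. These coefficients determine $L^\bs$ linearly. By Plancherel's formula,
\[
\|L^\bs\|^2=\sum_{\boldsymbol\lambda}\Big(\prod_j\dim W_{\lambda^j}\Big)\|\widehat L(\boldsymbol\lambda)\|_{HS}^2,
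\]
and Fact \ref{fact:young} gives the inequality.
\end{proof}

The next lemma is the source of all the cancellation. There are $n^{2s}$ tuples, but a symmetric tensor tested against a balanced one behaves as if it lived on only about $(ns)^s$ of them.

\begin{lemma}\label{lem:leaf}
Let $B$ be a tensor that is invariant under relabelling, with $|B(z)|\le\beta$ for all $z$. Then for every balanced tensor $G$,
\[
|\langle B,G\rangle|\le\beta\,(16ebns)^{s/2}\,\|G\|.
\]
\end{lemma}
\begin{proof}
The \emph{pattern} of a tuple is the partition of its $2s$ coordinates according to their values. Two tuples with the same pattern differ by a relabelling, so $B$ has a constant value $B_P$ on the tuples of each pattern $P$.

Introduce a variable $\xi_v$ for each $v\in V$. Let $\Lambda$ be the linear functional on polynomials that takes squarefree monomials to $1$ and all other monomials to $0$. It is multiplicative on polynomials in disjoint sets of variables. Let $\delta_P(z)$ indicate that $z$ is constant on each block $U$ of $P$, and in that case write $z(U)$ for the common value. Then
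\[
B(z)=\sum_PB_P\,\delta_P(z)\,\Lambda\Big(\prod_{U\in P}\xi_{z(U)}\Big).
\]
If $U$ is a singleton block of $P$, its coordinate enters the term of $P$ only through $\xi_{z(U)}$. Since $G$ is balanced, we can replace this factor by $\xi_{z(U)}-1$ without changing the inner product with $G$. Let $B'$ be the tensor obtained by doing this for all singleton blocks in all terms, so that $\langle B,G\rangle=\langle B',G\rangle$.

Let $z$ have pattern $Q$. Only the refinements $P$ of $Q$ contribute to $B'(z)$. Suppose that $P$ splits a block of $Q$ into $u$ singletons and $u'$ larger blocks. That block contributes the factor
\[
\Lambda\big(\xi^{u'}(\xi-1)^u\big)=\begin{cases}(-1)^u(1-u)&\text{if }u'=0,\\ (-1)^u&\text{if }u'=1,\\ 0&\text{if }u'\ge2.\end{cases}
\]
Over all ways of splitting a block of size $t$, the absolute values of these factors add up to $(t-1)+(2^t-t-1)=2^t-2$. Hence $|B'(z)|\le4^s\beta$, and $B'(z)=0$ if $Q$ has a singleton block.

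A tuple whose pattern has no singleton block uses at most $s$ vertices. If $s\le bn$, there are at most $\binom{bn}{s}s^{2s}\le(ebns)^s$ such tuples. If $s>bn$, the same bound exceeds the number of all tuples. Therefore $\|B'\|^2\le\beta^2(16ebns)^s$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

We shall also need the following elementary bound.

\begin{lemma}\label{lem:sup}
If a family $\mathcal F$ of functions on $\Omega$ spans a space of dimension at most $N$, and $\|f\|\le\rho$ for all $f\in\mathcal F$, then $\E\sup_{f\in\mathcal F}|f|\le\rho\sqrt N$.
\end{lemma}
\begin{proof}
Let $(g_i)$ be an orthonormal basis of the span. Then $f(\pi)^2\le\rho^2\sum_ig_i(\pi)^2$ for all $f\in\mathcal F$ and all $\pi$, and the right side has expectation at most $\rho^2N$.
\end{proof}

\section{Spanning Subgraphs of Random Permutation Graphs}\label{sec:perm}
This section is devoted to Theorem \ref{thm:main}, which we recall.

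\paragraph*{Theorem \ref{thm:main}.}{\it Fix $R$, $\Delta$ and $A$. There is $q=O_{R,A}(\Delta^6)$ with the following property. Let $\cH=\cH(n)$ be a family of $A$-sparse $R$-graphs of maximum degree at most $\Delta$, which is either $A$-small or consists of a single graph. Then {\it whp} $\bS_R(n,q)$ contains a copy of every member of $\cH$.}

\medskip
The plan is as follows. After defining the likelihood ratio $L_H$, we bound the norm of each of its levels in Lemma \ref{lem:level}, and the dimension of each level in Lemma \ref{lem:dim}. Together these prove the theorem with probability at least $0.9$ in place of $1-o(1)$. The remaining fluctuation of $L_H$ is caused by short cycles, and we then account for it exactly.

Set
\[
K=6\Delta|R|,\qquad D=2^{35}bA^4K^5,\qquad q=6\Delta D .
\]
Give each edge of $R$ a direction, and assign to it $6\Delta$ of the \emph{classes} $1,\dots,K$. The set of colors is $J=[K]\times[D]$. The color $(i,u)$ belongs to the class $i$, and its source and target are given by the corresponding edge of $R$. A uniform element of $\Omega$ is then $\bS_R(n,q)$, with directions and colors on its edges.

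Let $H\in\cH$. Direct its edges as prescribed by $R$, and arbitrarily inside a part. Distribute the resulting arcs among the appropriate classes so that each class is a matching with at most $n/2$ arcs. To do this, color the arcs over each edge of $R$ greedily with $2\Delta$ matchings, and cut each matching into three nearly equal pieces. We fix these choices once for each $H$.

The \emph{planted model} for $H$ is generated in three steps.
\begin{enumerate}
\item Choose a uniform relabelling $\phi$.
\item Give each arc of $H$ an independent uniform color from its class. Let $h_j$ be the set of arcs of $\phi(H)$ of color $j$. It is a partial injection from $X_j$ to $Y_j$, of some size $m_j\le n/2$.
\item Independently for each $j$, extend $h_j$ to a uniform bijection $\pi_j$.
\end{enumerate}
Let $L_H$ be the density of the resulting $\pi$ with respect to the uniform measure. It is invariant under relabelling. \emph{If $L_H(\pi)>0$, then $\pi$ contains a copy of $H$.} Below, $\bP$ and $\E$ refer to the uniform measure, and $\bP_H$ and $\E_H$ to the planted model.

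Since $L_H$ is a combination of indicators that prescribe at most $n/2$ arcs of each color, Fact \ref{fact:young} shows that $L_H^\bs=0$ unless every $s_j\le n/2$. We consider only such $\bs$. For a set $I\subseteq S$ of slots, let $r_j$ be the number of slots of color $j$ outside $I$, and put
\[
\omega_I=\prod_j\frac1{(n-m_j)_{r_j}}\le\Big(\frac{2e}n\Big)^{s-|I|}.
\]
An arc of $\pi_j$ either lies in $h_j$, or has a tail and a head that $h_j$ does not use. So, for proper $z$,
\begin{equation}\label{eq:theta}
\Theta_{L_H}(z)=\E_H\sum_{I\subseteq S}\omega_I\prod_{a\in I}\one[(x_a,y_a)\in h_{j(a)}]\prod_{a\notin I}\one[x_a\notin\dom h_{j(a)}]\,\one[y_a\notin\ran h_{j(a)}].
\end{equation}

Sparseness enters through the following estimate. Given $t$ arcs on $V$, each with a prescribed class,
\begin{equation}\label{eq:spread}
\bP_H[\text{they are distinct arcs of $\phi(H)$, with these classes}]\le(e^2A/n)^t .
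\end{equation}
To see this, let $F$ be the graph they form. We may assume that $F$ is isomorphic to a subgraph of $H$. As the classes are matchings, an embedding of $F$ in $H$ that respects classes and directions is determined by the image of one vertex from each component. So there are at most $n^{c(F)}$ such embeddings. Each agrees with $\phi^{-1}$ with probability at most $(e/n)^{v(F)}$. Now \eqref{eq:spread} follows from $v(F)\le2t$ and $n^{c(F)-v(F)}\le(A/n)^t$.

\begin{lemma}\label{lem:level}
For every $H\in\cH$ and $s\ge1$, we have $\|L_H^{=s}\|^2\le(2^{15}bA^2K/D)^s$.
\end{lemma}
\begin{proof}
Fix $\bs$ with total $s$. Let $E_I(z)$ be the event that
\begin{itemize}
\item $(x_a,y_a)\in h_{j(a)}$ for all $a\in I$, and
\item $x_a\in\dom h_{j(a)}$ and $y_a\in\ran h_{j(a)}$ for all $a\notin I$.
\end{itemize}
Define a tensor $B_H$ by
\begin{equation}\label{eq:B}
B_H(z)=\sum_{I\subseteq S}\E_H\big[\omega_I\one[E_I(z)]\big]
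\end{equation}
for proper $z$, and by $B_H(z)=0$ otherwise.

We claim that $\Pi\Theta_{L_H}=\Pi B_H$. Let $G$ be a balanced tensor supported on proper tuples. Take its inner product with the right side of \eqref{eq:theta}, where the sum may run over all tuples, and fix $I$ and the $h_j$. For $a\notin I$, the coordinate $x_a$ occurs in a single factor, namely $1-\one[x_a\in\dom h_{j(a)}]$. The constant $1$ contributes nothing, since $G$ is balanced. The same holds for $y_a$, and the two minus signs cancel. Hence $\langle\Theta_{L_H},G\rangle=\langle B_H,G\rangle$, which proves the claim.

Next we bound the entries of $B_H$. On $E_I(z)$, every $x_a$ is the tail of an arc of color $j(a)$. Since $z$ is proper, these $s$ arcs are distinct. Once $\phi$ is known, each of them is determined by its tail and its class. So, given $\phi$, they have the required colors with probability at most $D^{-s}$. Applying \eqref{eq:spread} to the arcs indexed by $I$, we obtain
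\[
0\le B_H(z)\le\sum_{I\subseteq S}\Big(\frac{2e}n\Big)^{s-|I|}\Big(\frac{e^2A}n\Big)^{|I|}D^{-s}\le\Big(\frac{2e^2A}{Dn}\Big)^s=:\beta .
\]
The tensor $B_H$ is invariant under relabelling. Lemma \ref{lem:leaf}, with $G=\Pi B_H$, therefore gives $\|\Pi B_H\|^2\le\beta^2(16ebns)^s$. Finally, the products $\prod_j\binom n{s_j}$ over all $\bs$ of total $s$ add up to at most $\binom{KDn}{s}$. By Lemma \ref{lem:plancherel},
\[
\|L_H^{=s}\|^2\le\Big(\frac{eKDn}{s}\Big)^s\Big(\frac{2e^2A}{Dn}\Big)^{2s}(16ebns)^s=\Big(\frac{64e^6bA^2K}{D}\Big)^s ,
\]
and $64e^6<2^{15}$.
\end{proof}

\begin{lemma}\label{lem:dim}
For every $s\ge1$, the functions $L_H^{=s}$ with $H\in\cH$ span a space of dimension at most $(16AK^2)^{2s}$.
\end{lemma}
\begin{proof}
We may assume that $\cH$ is $A$-small. Fix $\bs$ with total $s$. When $E_I(z)$ holds, call an arc of $H$ a \emph{witness} if, for some slot $a$, it has color $j(a)$ and its image under $\phi$ has tail $x_a$ or head $y_a$. The witnesses form a subgraph $F$ of $H$ with at most $2s$ arcs and no isolated vertices. The \emph{type} of $F$ is its isomorphism class as a digraph whose arcs are labelled by classes.

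Split the term of $I$ in \eqref{eq:B} according to $F$ and the coloring $\chi$ of $F$. The event that $E_I(z)$ holds with these witnesses and these colors depends only on $\phi|_{V(F)}$ and on the colors of $F$. Since $\phi|_{V(F)}$ is a uniform injection respecting the parts, the probability of this event depends on $(H,F,\chi)$ only through the isomorphism class of the colored digraph $(F,\chi)$.

Conditionally on this event, the arcs outside $F$ still have independent uniform colors. Let $f_j$ be the number of arcs of $F$ of color $j$, and note that $r_j\le f_j$. Define the \emph{profile} of $(I,F,\chi)$ to be the multiset of triples $(\text{class of }j,\,f_j,\,r_j)$, taken over the colors with $f_j\ge1$. The colors within a class are interchangeable. Hence the conditional expectation of $\omega_I$ is a number $\omega_H(\sigma)$ that depends only on $H$ and the profile $\sigma$.

Let $N_H(\tau)$ count the subgraphs of $H$ of type $\tau$. We have shown that
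\[
B_H=\sum_{\tau,\sigma}N_H(\tau)\,\omega_H(\sigma)\,B^{\tau,\sigma},
\]
where the tensors $B^{\tau,\sigma}$ do not depend on $H$, and the coefficients do not depend on $\bs$. Apply the linear maps of Lemma \ref{lem:plancherel} and sum over $\bs$. This puts every $L_H^{=s}$ in the span of a fixed set of functions, one for each pair $(\tau,\sigma)$.

At most $A^t(2K)^t$ types with $t$ arcs occur in $\cH$. A profile with $\sum_jf_j=t$ can be written as a word of length $t$, with $f_j$ consecutive letters for the color $j$. Each letter records the class, whether a new color begins there, and whether it is among the first $r_j$ letters of its color. So there are at most $(4K)^t$ such profiles. The number of pairs is at most $\sum_{t\le2s}(8AK^2)^t\le(16AK^2)^{2s}$.
\end{proof}

Put $\Err_s=\sup_{H\in\cH}|L_H-L_H^{\le s}|$.

\begin{corollary}\label{cor:tail}
For every $s\ge0$, we have $\E\,\Err_s\le64^{-s}/63$.
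\end{corollary}
\begin{proof}
Lemmas \ref{lem:sup}, \ref{lem:level} and \ref{lem:dim} give
\[
\E\sup_H|L_H^{=t}|\le\big(2^{23}bA^4K^5/D\big)^{t/2}=64^{-t}
\]
for $t\ge1$. Sum this over $t>s$.
\end{proof}

Since $L_H^{\le0}=1$, Markov's inequality yields
\begin{equation}\label{eq:const}
\bP\big[\,|L_H-1|<\tfrac14\text{ for all }H\in\cH\,\big]\ge1-\tfrac4{63}.
\end{equation}

We now turn to the short cycles. A \emph{cycle} of $\pi$ may traverse its arcs in either direction. Loops, and pairs of arcs with the same ends, count as cycles of lengths $1$ and $2$. Let $\cW_s$ be the finite set of isomorphism classes of colored cycles of length at most $s$ that can occur in $\pi$. For $w\in\cW_s$, let $Z_w$ be the number of cycles of $\pi$ in the class $w$, and let $\alpha_w=1/|\mathrm{Aut}(w)|$. Write $Z^s=(Z_w)_{w\in\cW_s}$. Let $\cE_s$ be the event that no connected subgraph of $\pi$ with at most $s$ arcs has more arcs than vertices.

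\begin{lemma}\label{lem:low}
On the event $\cE_s$, each $L_H^{\le s}$ is a function of $Z^s$.
\end{lemma}
\begin{proof}
The function $L_H^{\le s}$ is a combination of indicators of sets of at most $s$ colored arcs, and it is invariant under relabelling. Averaging over relabellings shows that it is a combination of counts of injective homomorphisms into $\pi$, from colored digraphs with at most $s$ arcs. By M\"obius inversion over identifications of vertices, these counts are polynomials in the numbers $\hom(\Gamma,\pi)$ of all homomorphisms from connected colored digraphs $\Gamma$ with at most $s$ arcs. (Each vertex of $\Gamma$ is assigned to a part, and homomorphisms respect this.)

Because each $\pi_j$ is a bijection, two operations on $\Gamma$ leave $\hom(\Gamma,\pi)$ unchanged. We may delete a vertex of degree one, together with its arc. We may also identify two arcs that have the same color and the same tail, or the same color and the same head. Apply these operations for as long as possible. If a single vertex without arcs remains, then $\hom(\Gamma,\pi)=n$. Otherwise $\Gamma$ has minimum degree at least two, and the arcs at each vertex differ in color or direction. The image of any homomorphism is then connected and has minimum degree at least two, so on $\cE_s$ it is a cycle. In this case $\hom(\Gamma,\pi)$ is a linear function of $Z^s$.
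\end{proof}

The following lemma is a computation with factorial moments, which we carry out in the Appendix.

\begin{lemma}\label{lem:poisson}
There are numbers $\theta_w(H)\in[2^{-|w|},4^{|w|}]$ such that the following hold for each fixed $s$, with error terms that are uniform in $H\in\cH$.
\begin{enumerate}
\item $\bP[\cE_s]=1-o(1)$ and $\bP_H[\cE_s]=1-o(1)$.
\item Under $\bP$, the vector $Z^s$ is within total variation distance $o(1)$ of a vector of independent Poisson variables with means $\alpha_w$. Under $\bP_H$ the same holds with means $\alpha_w\theta_w(H)$.
\end{enumerate}
\end{lemma}

The likelihood ratio of these two Poisson vectors is
\[
Q_H^s=\prod_{w\in\cW_s}\theta_w(H)^{Z_w}\,e^{\alpha_w(1-\theta_w(H))}.
\]

\begin{lemma}\label{lem:approx}
For each fixed $s\ge1$, we have $\bP\big[\sup_H|L_H-Q_H^s|>2^{-s}\big]\le2^{-s}+o(1)$.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the $\sigma$-algebra generated by $Z^s$ and $\cE_s$. By Lemma \ref{lem:low}, on $\cE_s$ we have $L_H^{\le s}=\E[L_H^{\le s}\mid\mathcal G]$, and hence
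\[
\sup_H\big|L_H-\E[L_H\mid\mathcal G]\big|\le\Err_s+\E[\Err_s\mid\mathcal G].
\]
By Corollary \ref{cor:tail}, the right side exceeds $2^{-s-1}$ with probability at most $2^{-s}$.

On the event $\{Z^s=\zeta\}\cap\cE_s$, the conditional expectation $\E[L_H\mid\mathcal G]$ is the ratio of the probabilities of that event under $\bP_H$ and $\bP$. For each fixed $\zeta$, Lemma \ref{lem:poisson} shows that this ratio is $Q_H^s+o(1)$, uniformly in $H$. As $Z^s$ is tight and $\cE_s$ holds {\it whp}, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an integer $r\ge4$, and put $\gamma=2^{-r}$. The numbers $\theta_w(H)$ with $w\in\cW_r$ lie between positive constants, and $Z^r$ is tight. So there is a constant $\eta=\eta(r)>0$ such that
\begin{equation}\label{eq:eta}
\bP\big[\inf_HQ_H^r\ge\eta\big]\ge1-\gamma-o(1).
\end{equation}
Fix $s>r$ with $2^{-s}<\eta/2$, and consider the events
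\[
\mathcal A=\Big\{\inf_HQ_H^r\ge\tfrac12\Big\},\qquad\mathcal B=\Big\{\inf_HQ_H^s/Q_H^r<\tfrac12\Big\}.
\]
By \eqref{eq:const} and Lemma \ref{lem:approx}, $\bP[\mathcal A]\ge\frac12$. On $\mathcal A\cap\mathcal B$, some $H$ satisfies $Q_H^r-Q_H^s>\frac14>2^{-r}+2^{-s}$. Applying Lemma \ref{lem:approx} to both $r$ and $s$, we get $\bP[\mathcal A\cap\mathcal B]\le2\gamma+o(1)$.

Now $\mathcal A$ depends only on the cycles of length at most $r$, and $\mathcal B$ only on those of length in $(r,s]$. By Lemma \ref{lem:poisson}, $\bP[\mathcal A\cap\mathcal B]=\bP[\mathcal A]\,\bP[\mathcal B]+o(1)$. Therefore $\bP[\mathcal B]\le4\gamma+o(1)$.

Combine this with \eqref{eq:eta} and Lemma \ref{lem:approx}. With probability at least $1-6\gamma-o(1)$, every $H\in\cH$ satisfies
\[
L_H\ge Q_H^s-2^{-s}\ge\tfrac12Q_H^r-2^{-s}\ge\tfrac\eta2-2^{-s}>0 ,
\]
and then $\pi$ contains a copy of every $H\in\cH$. Since $r$ was arbitrary, this happens {\it whp}.
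\end{proof}

\section{Random Regular Graphs and the Sharp Threshold}\label{sec:threshold}
It remains to find the permutation graph inside the two classical models. For regular graphs this is done by known contiguity results.

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Let $R$ be a single loop. Apply Theorem \ref{thm:main}, with $A=16$, to the family of all trees on $[n]$ of maximum degree at most $\Delta$. It gives $q=O(\Delta^6)$ such that the union of $q$ random permutations is $\Delta$-universal {\it whp}.

This union is simple with probability bounded away from zero. Greenhill, Janson, Kim and Wormald \cite{GJKW} proved that, for fixed $q\ge2$ and conditioned on being simple, it is contiguous to $\bG_{n,2q}$. That is, the same properties hold {\it whp} in both. So $\bG_{n,2q}$ is $\Delta$-universal {\it whp}. Finally, an increasing property that holds {\it whp} in $\bG_{n,d'}$ for some fixed $d'\ge2$ also holds {\it whp} in $\bG_{n,d}$ for every fixed $d\ge d'$ (see \cite[Chapter 9]{JLR}). We may take $d_0=2q$.
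\end{proof}

For the binomial model we use a coupling. Let $X$ and $Y$ be sets of size $n$ that are either equal or disjoint, and let $G$ be $\bG(n,p)$ or $\bG(n,n,p)$ on $X\cup Y$ accordingly. The \emph{opposite side} of a vertex of $X$ is $Y$, and vice versa.

\begin{lemma}\label{lem:coupling}
Fix $q$, and let $p\ge\frac{\log n+(12q+4)\log\log n}{n}$. Then $G$ can be coupled with $q$ independent uniform bijections $\pi_1,\dots,\pi_q:X\to Y$ so that, {\it whp}, $G$ contains all the edges $x\pi_j(x)$ other than loops.
\end{lemma}
\begin{proof}
Put $h=6q$. In the \emph{$h$-out model}, every vertex makes $h$ independent uniform picks from its opposite side, and is joined to the vertices it picks.

We first find the bijections in this model. For each $j$, form an auxiliary bipartite graph on disjoint copies of $X$ and $Y$, using three fresh picks for each vertex of each copy. {\it Whp} each of these triples contains two distinct vertices. Walkup's theorem \cite{Wal} states that a bipartite graph on $n+n$ vertices, in which every vertex picks two distinct neighbors uniformly at random, has a perfect matching {\it whp}. Let $\pi_j$ be a uniformly chosen perfect matching of the auxiliary graph, or a uniform bijection if there is none. By symmetry $\pi_j$ is uniform, and the $\pi_j$ are independent. It therefore suffices to couple $G$ so that it contains the $h$-out graph {\it whp}.

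Let $2\mu=\log n+(2h+4)\log\log n$. Give each vertex $u$ an independent Poisson process of rate $1$ on $[0,\infty)$, and mark each point with an independent uniform vertex from the opposite side. Join $u$ to its marks from the time interval $[0,\mu]$. Edges then appear independently with probability $1-e^{-2\mu/n}\le p$, so we may regard this graph as a subgraph of $G$.

Let $t_u$ be the time of the $h$th point of $u$, and let $U=\{u:t_u>\mu\}$. A vertex lies in $U$ with probability
\[
O(\mu^{h-1}e^{-\mu})=O(n^{-1/2}\log^{-3}n),
\]
so {\it whp} $|U|\le\sqrt n/\log^2n$. Each $u\notin U$ picks its first $h$ marks. Call its marks from the interval $(t_u,\mu]$ \emph{spare}.

Condition on all the $t_u$. By the law of large numbers, {\it whp} they have average at most $h+1$ on each side. The number of times that a given $v\in U$ occurs as a spare mark is then Poisson with mean at least $\mu-h-1$. It is less than $h$ with probability $O(n^{-1/2}\log^{-3}n)$. Also, the probability that some vertex has two spare marks in $U$ is $O(n(\mu|U|/n)^2)=o(1)$. So {\it whp} every $v\in U$ is a spare mark at least $h$ times, and no vertex has two spare marks in $U$. On this event, let each $v\in U$ pick, in random order, $h$ random vertices among those that have $v$ as a spare mark. Every pick other than a loop is an edge of $G$.

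Now condition only on $U$ and on this event. The picks of the vertices outside $U$ are independent and uniform, and they are independent of the spare marks. The spare marks are exchangeable among the vertices outside $U$ on each side. So the picks of the vertices in $U$ are uniformly distributed, subject to being distinct and outside $U$. Independent uniform picks have these two properties with probability $1-O(|U|^2/n)=1-o(1)$. Thus the law of all the picks is within total variation distance $o(1)$ of the $h$-out model, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gnp}]
For the first item, combine Lemma \ref{lem:coupling} with Theorem \ref{thm:main}, applied as in the proof of Theorem \ref{thm:reg}.

For the second, split the larger side of $\bG(k,rk,p)$ into $r$ parts of size $k$, and let $R$ be the star with $r$ edges. Every forest with color classes of sizes $k$ and $rk$ can be placed on the vertex set as an $R$-graph. Let $q$ be given by Theorem \ref{thm:main} for those of maximum degree at most $\Delta$. The host graph is a union of $r$ independent copies of $\bG(k,k,p)$. Applying Lemma \ref{lem:coupling} to each of them shows that {\it whp} it contains $\bS_R(k,q)$, and the result follows.
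\end{proof}

\section{Concluding Remarks}\label{sec:conc}
\begin{itemize}
\item Bounded degree $\Delta$-universal graphs on $n$ vertices were constructed by Bhatt, Chung, Leighton and Rosenberg \cite{BCLR}. For any fixed $g$, the graph $\bG_{n,d}$ has girth greater than $g$ with probability bounded away from zero. So Theorem \ref{thm:reg} gives such graphs with arbitrarily large girth, and with a degree that does not depend on the girth. The proof of Lemma \ref{lem:coupling} also shows that the random $h$-out graph is $\Delta$-universal {\it whp} for some $h=O(\Delta^6)$.
\item We have not answered the question of \cite{AKS} for all expanders. Corollary \ref{cor:tail} averages over the host graph, and says nothing about a given one. The argument also supplies no efficient way of finding the embeddings.
\item Theorem \ref{thm:gnp} determines the threshold up to the coefficient of $\log\log n$. Does the random graph process become $\Delta$-universal, {\it whp}, at the moment it acquires a Hamilton path? A version of Theorem \ref{thm:main} with a few vertices prescribed seems the natural first step.
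\item The bipartite statement uses that $k$ divides $n$, so that the host splits into parts of equal size. We expect $\frac{\log n}{k}$ to remain the sharp threshold whenever $n/k$ is bounded, as it is for NMP.
\item We made no attempt to optimize $d_0$. A tree whose internal vertices all have degree $\Delta$ has a dominating set of size about $n/(\Delta-1)$, which suggests that the true order of $d_0$ may be $\Delta\log\Delta$.
\end{itemize}

\section*{Appendix: Short cycles in the planted model}
\begin{proof}[Proof of Lemma \ref{lem:poisson}]
All error terms below are uniform in $H$. For fixed $t$, any $t$ given colored arcs are present with probability $O(n^{-t})$. This is clear under $\bP$, and under $\bP_H$ it follows from \eqref{eq:theta} and \eqref{eq:spread}. Hence a fixed digraph with more arcs than vertices has $O(1/n)$ copies in expectation. This proves the first item. It also shows that, in the joint factorial moments of the $Z_w$, we need only count vertex-disjoint cycles.

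Let $\Gamma$ be a disjoint union of cycles $w_1,\dots,w_k\in\cW_s$. Under $\bP$, the expected number of injective homomorphisms from $\Gamma$ to $\pi$ is $1+o(1)$. We show that under $\bP_H$ it is $\prod_i\theta_{w_i}(H)+o(1)$. This count is invariant under relabelling, so we may take $\phi$ to be the identity.

Apply \eqref{eq:theta} to each placement of $\Gamma$, and collect the terms with the same set $I$ of arcs. An $A$-sparse graph has no cycle of length at most $s$ once $n>A^s$. So $I$ must omit an arc from every $w_i$. Deleting the $r$ arcs outside $I$ then cuts $\Gamma$ into $r$ paths, some of which may be single vertices. Choose one end of each path $P$ as its start.

Call a vertex $x$ \emph{good for $P$} if two conditions hold. First, the colored graph $H$ contains a copy of $P$ that starts at $x$; such a copy is unique. Second, at its ends, $H$ has no arc with the color and direction of a deleted arc at the corresponding end of $P$. Let $\kappa(P)$ be the probability that a uniform vertex of the appropriate part is good for $P$.

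A placement that contributes to the term of $I$ is determined by the images of the $r$ starts, and each of these must be good for its path. All but $O(n^{r-1})$ choices of the images are pairwise at distance more than $2s+2$ in $H$. For these choices the paths are disjoint, and the events of being good depend on the colors of disjoint bounded sets of arcs, so they are independent. Given those colors, each $m_j$ is {\it whp} within $o(n)$ of its mean $\bar m_j\le n/2$, and $\omega_I=O(n^{-r})$ always. The total contribution of $I$ is therefore
\[
\prod_{a\notin I}\Big(1-\frac{\bar m_{j(a)}}n\Big)^{-1}\prod_P\kappa(P)+o(1).
\]
The sum of the main terms over $I$ factorizes over the cycles. The factor of a cycle $w$ is
\[
\theta_w(H):=\sum_{I\subsetneq E(w)}\ \prod_{a\in E(w)\setminus I}\Big(1-\frac{\bar m_{j(a)}}n\Big)^{-1}\prod_P\kappa(P),
\]
where $P$ now runs over the paths into which $w$ is cut. There are fewer than $2^{|w|}$ terms, each at most $2^{|w|}$. For $I=\emptyset$ the paths are single vertices, each with $\kappa(P)\ge1-2/D\ge\frac12$. Hence $2^{-|w|}\le\theta_w(H)\le4^{|w|}$.

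Dividing by automorphisms, we see that each joint factorial moment of the $Z_w$ agrees, up to $o(1)$, with that of the stated Poisson vector. Suppose that the second item failed along some sequence of graphs $H$. Pass to a subsequence on which $\theta_w(H)$ converges for every $w\in\cW_s$. The method of moments \cite[Chapter 6]{JLR} then gives convergence to the limiting Poisson vector in distribution, and hence in total variation, since the variables are integer valued. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AKS} N. Alon, M. Krivelevich and B. Sudakov, Embedding nearly-spanning bounded degree trees, \emph{Combinatorica} 27 (2007).
\bibitem{BK} N. Balachandran and D. Kush, The normalized matching property in random and pseudorandom bipartite graphs, arXiv:1908.02628.
\bibitem{BCLR} S. N. Bhatt, F. R. K. Chung, F. T. Leighton and A. L. Rosenberg, Universal graphs for bounded-degree trees and planar graphs, \emph{SIAM J. Discrete Math.} 2 (1989).
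\bibitem{DHZ} S. Diskin, I. Hoshen and M. Zhukovskii, Tree tilings in random regular graphs, preprint (2024).
\bibitem{DMMPS} N. Dragani\'c, R. Montgomery, D. Munh\'a Correia, A. Pokrovskiy and B. Sudakov, Hamiltonicity of expanders: optimal bounds and applications, preprint (2024).
\bibitem{EFP} D. Ellis, E. Friedgut and H. Pilpel, Intersecting families of permutations, \emph{J. Amer. Math. Soc.} 24 (2011).
\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021).
\bibitem{GLS} S. Glock, L. Lichev and A. Sgueglia, A hitting-time version of Kotzig's conjecture in random graphs, arXiv:2611.02128.
\bibitem{GJKW} C. Greenhill, S. Janson, J. H. Kim and N. C. Wormald, Permutation pseudographs and contiguity, \emph{Combin. Probab. Comput.} 11 (2002).
\bibitem{HN} Y. Han and J. Niles-Weed, Approximate independence of permutation mixtures, preprint (2024).
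\bibitem{HKS} D. Hefetz, M. Krivelevich and T. Szab\'o, Sharp threshold for the appearance of certain spanning trees in random graphs, \emph{Random Structures Algorithms} 41 (2012).
\bibitem{HMMP} J. Hyde, N. Morrison, A. M\"uyesser and M. Pavez-Sign\'e, Spanning trees in pseudorandom graphs via sorting networks, preprint (2023).
\bibitem{Jan} S. Janson, Random regular graphs: asymptotic distributions and contiguity, \emph{Combin. Probab. Comput.} 4 (1995).
\bibitem{JLR} S. Janson, T. {\L}uczak and A. Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.
\bibitem{KLW} J. Kahn, E. Lubetzky and N. Wormald, The threshold for combs in random graphs, \emph{Random Structures Algorithms} 48 (2016).
\bibitem{Kri} M. Krivelevich, Embedding spanning trees in random graphs, \emph{SIAM J. Discrete Math.} 24 (2010).
\bibitem{KWB} D. Kunisky, A. S. Wein and A. S. Bandeira, Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio, preprint (2019).
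\bibitem{Mon0} R. Montgomery, Sharp threshold for embedding combs and other spanning trees in random graphs, preprint (2014).
\bibitem{Mon} R. Montgomery, Spanning trees in random graphs, \emph{Adv. Math.} 356 (2019).
\bibitem{MNSZ} E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A second moment proof of the spread lemma, preprint (2022).
\bibitem{RW} R. W. Robinson and N. C. Wormald, Almost all regular graphs are Hamiltonian, \emph{Random Structures Algorithms} 5 (1994).
\bibitem{Sag} B. E. Sagan, \emph{The Symmetric Group}, 2nd ed., Springer, 2001.
\bibitem{Wal} D. W. Walkup, Matchings in random regular bipartite digraphs, \emph{Discrete Math.} 31 (1980).
\end{thebibliography}

\end{document}
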